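\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\Oc}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Ha}{\mathcal H^2}
\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}

\title[Long-range order in densest sphere packings]{Long-range orientational order in densest finite sphere packings}
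\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study packings of equal balls in a large three-dimensional container which miss the Kepler bound by at most a surface term. All densest packings are of this kind. We prove that they have long-range orientational order: in most cubes of macroscopic size, most balls have twelve neighbours arranged nearly as in one close packing of fixed orientation. The rescaled orientations are compact up to the choice of stacking, and their limits have zero approximate gradient. For infinite packings, a density deficit $\ep$ forces orientational order on the length scale $1/\ep$, which is optimal. The compactness theorem also covers a class of short-range elastic pair potentials.

The obstacle is that twin boundaries cost nothing, can have area comparable to the volume, and generate a dense group of rotations. We overcome it by means of conservation laws built from the spectral gap of this group.
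\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The crystallization problem asks why interactions between nearby particles produce order over macroscopic distances \cite{BL}. In the plane it is well understood for the sticky discs of Heitmann and Radin \cite{HR,AFS}. For that model De Luca, Novaga and Ponsiglione \cite{DNP} showed that an energy excess of the order of the perimeter already forces the lattice orientation to be compact at the macroscopic scale, and they asked what happens for less rigid interactions. The full $\Gamma$-limit was found in \cite{FKS}, and \cite{KZ} treats general rigid energies which favour one given lattice.

In space, the basic models do not favour one lattice. Triangular layers can be stacked in uncountably many ways, and the resulting \emph{Barlow packings} all have the same density and the same number of contacts. This degeneracy is removed in \cite{FlT} by interactions which select the face-centred cubic lattice, and in \cite{CKL} by prescribing the lattice. For hard spheres, Hales's proof of the Kepler conjecture \cite{H1} identifies the optimal density and the optimal arrangements around one ball. It does not compare distant parts of a densest packing of a large container. Such a packing need not be a piece of a close packing \cite{Sch}, and the density bound alone leaves room for as many defects as there are balls along the wall. The stability theorems for general packings that we know of, such as \cite{FT} in the plane and \cite{BRR} in dimensions $8$ and $24$, are local or nearly so. In \cite{BRR} a density deficit $\ep$ gives control of positions in windows of size $|\log\ep|/\log|\log\ep|$, and an example shows that $1/\ep$ is the most one can hope for.

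Here we prove long-range orientational order for hard spheres in $\R^3$. Fix a Lipschitz container $K$ and a tolerance $\delta>0$. \emph{There is $s>0$ such that, for every large $\lambda$ and every densest packing of balls of unit diameter centred in $\lambda K$, one can assign a rotation to each cube of a grid of side $s\lambda$ so that all but a fraction $\delta$ of the balls have twelve neighbours placed, up to $\delta$, as in a Barlow packing with the rotation of their cube} (Theorem \ref{thm:container}). The number of cubes does not grow with $\lambda$. The same holds for packings with $O(\lambda^2)$ fewer balls than the maximum, and this is the largest loss one can allow. For infinite packings we obtain a stability version of the Kepler conjecture, for orientations, at the optimal scale $1/\ep$ (Theorem \ref{thm:infinite}). We also prove a three-dimensional counterpart of the compactness theorem of \cite{DNP}, with a limit orientation whose approximate gradient vanishes (Theorem \ref{thm:compact}). It applies to hard spheres, to sticky spheres, and to elastic potentials like those of Radin's soft discs \cite{Ra} (Corollary \ref{cor:soft}).

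Let us explain why the planar argument is not available. In \cite{DNP} every jump of the orientation is paid for, so the energy gives a $BV$ bound. In space, a cubic crystal meets its mirror image along any of four families of planes at no cost. These \emph{twin boundaries} can have total area of order $\lambda^3$. Moreover, repeated twinning produces a dense set of orientations, so no nonconstant continuous function of the orientation is unaffected by it. The orientations related by exact twinning form a tree \cite{Sw,RMRK}. However, the balls of a dense packing need not touch, and an arbitrarily small distortion connects distant vertices of this tree. One has to exclude that a hierarchy of twins and small distortions rotates the crystal almost for free.

The proof has three parts. First, Hales's inequality bounds a surface functional of the orientation which vanishes on twin boundaries. Second, we prove a conditional rigidity estimate: if the disordered balls can be covered by a set of small area, then the orientation lifts to the tree, and the div--curl lemma confines it to one edge. Third, we show that a disordered ball of radius $r$ costs at least a fixed multiple of $r^2$. For this we take a ball of almost least normalized cost. The conditional estimate applies in its small sub-balls, and the information is spread to the whole ball by vector fields which are divergence-free across all twin boundaries. We construct enough of these fields in the Appendix, using the spectral gap theorem of Bourgain and Gamburd \cite{BG1,BG2}.

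These vector fields play the part of the entropies in compensated compactness, as in \cite{DKMO}. Rigidity of twinned structures has been studied for martensites \cite{CO}, where there are finitely many phases and interfaces have a cost. Orientation fields with zero approximate gradient also arise as limits of planar dislocation models \cite{LL,FGS}.

Some questions remain open. Our results concern orientations, not positions. We do not prove that the limit orientation is constant on the pieces of a Caccioppoli partition, as it is in \cite{DNP}, and we do not compute a $\Gamma$-limit. Our constants are obtained by compactness and are not explicit.

\section{Setting of the problem}

We write $B_r(x)$ for open balls and $B_r=B_r(0)$. The letters $C,c$ denote positive absolute constants which may change from line to line. Matrices carry the Frobenius norm, so that the distance on $\SO$ is invariant under left and right multiplication.

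\subsection{Packings}
A \emph{packing} is a set $X\subset\R^3$ whose points have mutual distances at least $1$. It is \emph{saturated} if no point can be added. The face-centred cubic lattice is
\[
\Lambda:=2^{-1/2}\{z\in\Z^3:\ z_1+z_2+z_3\text{ is even}\},
\]
and $\V$ is the set of its twelve unit vectors. Let $n_1,\dots,n_4$ be the unit vectors in the directions $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$, $(-1,-1,1)$, and let $\tau_i:=2n_i\otimes n_i-I$ be the half-turn about $n_i$. We have
\begin{equation}\label{eq:normals}
\sum_i n_i=0,\qquad n_i\cdot n_j=-\tfrac13\ \ (i\ne j),\qquad \sum_i n_i\otimes n_i=\tfrac43 I .
\end{equation}

A \emph{Barlow packing} is a two-sided infinite stack of parallel unit triangular lattices, each resting in the hollows of the previous one. It has $\sqrt2$ points per unit volume, and its contact vectors lie in $R(\V\cup\tau_1\V)$ for some $R\in\SO$. Accordingly, we say that a point $x$ of a packing $X$ is \emph{$(R,\delta)$-aligned} if there are twelve points $y\in X$ with
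\[
\dist\big(y-x,\ R(\V\cup\tau_1\V)\big)\le\delta .
\]

\subsection{Orientations and the twinning tree}
Let $\Oc$ be the group of the $24$ rotations preserving $\Lambda$. An \emph{orientation} is a coset $[R]=R\Oc$, and $\M:=\SO/\Oc$ carries the quotient distance $d$. If $o\in\Oc$, then for each $i$ there is $j$ with $on_i=\pm n_j$ and $o\tau_i=\tau_jo$. Hence the four \emph{twins} $[R\tau_i]$ of $[R]$ do not depend on the representative $R$. A \emph{twin pair} is a set $b=\{[R],[R\tau_i]\}$; by changing $R$ one can always take $i=1$.

Let $W$ be the group generated by $\tau_1,\dots,\tau_4$. The following fact goes back to \cite{Sw}.

\begin{lemma}\label{lem:free}
The group $W$ is the free product of the four groups $\{I,\tau_i\}$, and $W\cap\Oc=\{I\}$.
\end{lemma}
\begin{proof}
Put $p_i=\sqrt3\,n_i\in\Z^3$. Then $3\tau_i\equiv2p_i\otimes p_i$ modulo $3$. If $k\ge1$ and consecutive indices are distinct, it follows that $3^k\tau_{i_1}\cdots\tau_{i_k}\equiv\pm p_{i_1}\otimes p_{i_k}\not\equiv0$. So $\tau_{i_1}\cdots\tau_{i_k}$ is not an integer matrix.
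\end{proof}

Thus $W$, with the edges $\{v,v\tau_i\}$, is a $4$-regular tree. The set $\Gamma:=W\Oc$ is a group, and each of its elements is uniquely a product $wo$. For every $R$ the map $w\mapsto[Rw]$ is injective on $W$. Its image is the \emph{family} of $[R]$, and two families are equal or disjoint.

The \emph{branch} $S=S(v,i)$ at $v$ is the set of vertices closer to $v\tau_i$ than to $v$, and its \emph{normal} is $n_S:=vn_i$. Its complement is the branch $S(v\tau_i,i)$, which has the same normal. Every probability measure on $W$ has a \emph{median}, that is, a vertex at which all four branches have mass at most $\frac12$. To find one, keep moving into a branch of mass larger than $\frac12$ as long as there is one.

\begin{lemma}\label{lem:cross}
Let $R\in\SO$, and for each branch $S$ let $f_S:B_2\to[0,1]$ be a measurable function of $x\cdot Rn_S$. Assume that, almost everywhere,
\[
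f_S+f_{W\setminus S}=1,\qquad f_{S(v,i)}\,f_{S(v,j)}=0\quad(v\in W,\ i\neq j),
\]
and that each $f_{S(I,i)}$ has mean at most $\frac12$ on $B_1$. Then, for some $i$, we have $f_S=0$ a.e.\ in $B_1$ for the six branches $S(I,j)$, $S(\tau_i,j)$, $j\ne i$, which partition $W\setminus\{I,\tau_i\}$.
\end{lemma}
\begin{proof}
Call $S$ present if $f_S$ does not vanish a.e.\ in $B_1$. Two planes which meet $B_1$, and whose unit normals have scalar product $\pm\frac13$, intersect within distance $\sqrt3<2$ of the origin. So if two branches at one vertex were present, the product of their functions would be positive on a subset of $B_2$ of positive measure. Hence at most one branch is present at each vertex. Choose $i$ so that no $S(I,j)$ with $j\ne i$ is present. The function of $S(\tau_i,i)=W\setminus S(I,i)$ has mean at least $\frac12$ on $B_1$, so no other branch at $\tau_i$ is present.
\end{proof}

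\subsection{A surface energy with free twin boundaries}
An \emph{orientation field} on a bounded open set $U$ is a map $u:U\to\M$ which is constant on each of finitely many convex polyhedra with disjoint interiors covering $U$. On $\R^3$ we require this locally. We denote by $J_u$ the jump set, by $\nu$ its unit normal and by $u^\pm$ the traces. On $J_u$ we define
\begin{align*}
h&:=\min\Big\{d(u^-,u^+),\ \min|R^+-R^-\tau_i|\Big\},\\
g&:=\min\Big\{d(u^-,u^+),\ \min\big(|R^+-R^-\tau_i|+|\nu\times R^-n_i|+|\nu\times R^+n_i|\big)\Big\},
\end{align*}
where the inner minima are over $R^\pm\in u^\pm$ and $i\in\{1,\dots,4\}$. Then $h\le g$. The function $h$ measures the misorientation up to one twinning, while $g$ vanishes only on twin boundaries with the correct normal. We set
\[
\G(u,A):=\int_{J_u\cap A}g\ud\Ha .
\]

\subsection{Defect energy and orientation of a packing}\label{sec:cells}
A Barlow packing is the vertex set of a face-to-face tiling by regular unit tetrahedra and octahedra, with eight tetrahedra and six octahedra at each vertex. Each such regular cell is a translate of a cell of $R\Lambda$ for a unique orientation $[R]$. If two regular cells are glued along a face, then they have the same orientation when they are of different kinds. Otherwise their orientations are $[R]$ and $[R\tau_i]$, with $Rn_i$ normal to the face.

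Fix a small absolute constant $\delta_0>0$. Two packings are \emph{close} in a ball if every point of either one in that ball lies within $\delta_0$ of the other packing. Given a packing $X$, we call $z\in\Z^3$, and the cube $q_z:=z+[0,1)^3$, \emph{regular} if $X$ is close to a Barlow packing in $B_{20}(z)$, and \emph{singular} otherwise. A \emph{bond} is a pair of distinct points $x,y\in X$ with $|x-y|\le1.1$, and its \emph{elongation} is $|x-y|-1\ge0$. On a singular cube we put $e:=1$. On a regular cube $q_z$ we let $e$ be the sum of the elongations of the bonds in $B_{10}(z)$. The \emph{defect energy} is
\[
\E_X(A):=\int_Ae\ud x .
\]

If $z$ is regular, moving the vertices of the Barlow tiling to the nearby points of $X$ gives a face-to-face tiling of a region containing $B_{15}(z)$ by convex polyhedra, the \emph{cells} of $X$. They are determined by the bonds, so they do not depend on $z$. The regular tetrahedron and octahedron are infinitesimally rigid. Hence every cell has a regular \emph{model} whose vertices differ from its own by at most $C$ times the total elongation of its edges. We fix one model for each cell, and give the cell the orientation of its model.

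For $x$ in a regular cube, let $u_X(x)$ be the orientation of the cell containing $x$. On singular cubes put $u_X:=[I]$. The jump set of $u_X$ has bounded area in each unit cube, and $g\le Ce$ on a face between two cells in a regular cube. Therefore
\begin{equation}\label{eq:GE}
\G(u_X,A)\le C\,\E_X(A+B_2).
\end{equation}

\subsection{Preliminaries on sphere packings}
We use two theorems of Hales. We denote by $\mathrm{Vor}(x)$ the Voronoi cell of $x\in X$.

\begin{theorem}[\cite{H1}]\label{thm:hales}
For every saturated packing $X$ there is a function $A:X\to\R$ such that $\xi(x):=|\mathrm{Vor}(x)|+A(x)-2^{-1/2}$ and $A$ have the following properties.
\begin{itemize}
\item[(a)] $\sum_{x\in X\cap B}A(x)\le Cr^2$ for every ball $B$ of radius $r\ge1$.
\item[(b)] $\xi\ge0$.
\item[(c)] For every $\alpha>0$ there is $\xi_0>0$, independent of $X$, such that every $x$ with $\xi(x)<\xi_0$ has twelve neighbours within distance $1+\alpha$.
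\end{itemize}
\end{theorem}

These are the main results stated in \cite[Section 1]{H1}, rescaled to unit diameter. In the language of that paper, $\xi$ is a positive multiple of the difference between $8\,pt$ and the score, which is a continuous function on the compact space of decomposition stars. The maximum $8\,pt$ is attained only when the central ball has the cubic or the hexagonal kissing arrangement, and (c) follows by compactness. The constant in (a) is absolute because $A$ only redistributes volume between nearby points; see also the proof of \cite[Proposition 3.14]{FH}.

\begin{theorem}[\cite{H2}]\label{thm:twelve}
A nonempty packing in which every point has twelve neighbours at distance $1$ is a Barlow packing.
\end{theorem}

\begin{corollary}\label{cor:local}
There are $\alpha_0\in(0,0.1)$ and $\rho\ge50$ with the following properties. No point of a packing $X$ has thirteen neighbours within distance $1+\alpha_0$. If $x\in X$ and every point of $X\cap B_\rho(x)$ has twelve neighbours within distance $1+\alpha_0$, then $X$ is close to a Barlow packing in $B_{50}(x)$.
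\end{corollary}
\begin{proof}
Otherwise take counterexamples with $\alpha_0\to0$ and $\rho\to\infty$, with the point in question at the origin. A subsequence converges locally to a packing. This limit contradicts either the fact that the kissing number is twelve \cite{SvW} or Theorem \ref{thm:twelve}.
\end{proof}

\subsection{Preliminaries from analysis}
For $BV$ functions, the coarea formula, the relative isoperimetric inequality and approximate differentiability see \cite{AFP}. For Young measures see \cite{Ev}. We need the following form of the div--curl lemma of Murat and Tartar \cite{Ev}: if $F_k\rightharpoonup F$ and $G_k\rightharpoonup G$ weakly$^*$ in $L^\infty$, and $\curl F_k$ and $\dive G_k$ are bounded as measures, then $F_k\cdot G_k\to F\cdot G$ in distributions.

We also use the Korn--Poincar\'e inequality in $L^1$ \cite{Te}: for a Lipschitz field $v$ on a cube $Q$ of side $t$ there is an affine map $a$ with skew gradient such that $\|v-a\|_{L^1(Q)}\le Ct\,\|\nabla v+\nabla v^T\|_{L^1(Q)}$.

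\section{Rigidity analysis}

The goal of this section is the following theorem, which makes no reference to packings. It requires no bound on the area of $J_u$. The set $\Sigma$ is needed only for Theorem \ref{thm:compact}, and may be taken empty on a first reading.

\begin{theorem}\label{thm:rigid}
For every $\delta\in(0,1)$ there are $\eta>0$ and $C_\delta$ with the following property. Let $u$ be an orientation field on $B_{24}$ and let $\Sigma\subset J_u$ be a Borel set, with $\G(u,B_{24})+\Ha(\Sigma)<\eta$. Then there is a twin pair $b$ such that
\begin{equation}\label{eq:rigid}
\Big|\Big\{x\in B_1:\ d(u(x),b)>C_\delta\int_{J_u\setminus\Sigma}h\ud\Ha\Big\}\Big|\le\delta .
\end{equation}
\end{theorem}

\subsection{Lifting to the tree}
The finite set $\Gamma_1:=\{I,\tau_1,\dots,\tau_4\}\Oc$ is closed under inversion. Fix $\kappa\in(0,10^{-4})$ so small that a product of four elements of $\Gamma_1$ is within $8\kappa$ of $I$ only if it equals $I$. Two rotations $R,R'$ are \emph{linked} if $|R'-R\gamma|\le2\kappa$ for some $\gamma\in\Gamma_1$. This element $\gamma=\gamma(R,R')$ is unique, and $\gamma(R',R)=\gamma(R,R')^{-1}$. If $R_1,R_2,R_3,R_4$ are cyclically linked, repetitions being allowed, then
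\begin{equation}\label{eq:cocycle}
\gamma(R_1,R_2)\,\gamma(R_2,R_3)\,\gamma(R_3,R_4)\,\gamma(R_4,R_1)=I .
\end{equation}

A ball $B$ is \emph{ordered} for $u$ if there is a twin pair $b$ with $|\{x\in B:d(u(x),b)>\kappa\}|\le\kappa|B|$. Otherwise it is \emph{disordered}. A measure $\sigma$ \emph{controls} $u$ in $U$ if
\[
\sigma(B_{2r}(x))\ge r^2\qquad\text{for every disordered ball $B_r(x)$ with }B_{2r}(x)\subset U .
\]

\begin{lemma}\label{lem:lift}
Let $\sigma$ control $u$ in $B_{24}$, let $\sigma(B_{24})+\G(u,B_{24})<\eta$, and put $Q_0:=(-2,2)^3$. There are a finite union $Z$ of closed balls and cubes, and $BV$ maps $P:Q_0\to\SO$ and $w:Q_0\to W$ taking finitely many values, such that:
\begin{itemize}
\item[(i)] $|Z|+\Ha(\partial Z)\le C\eta$;
\item[(ii)] $u=[Pw]$ a.e.\ in $Q_0\setminus Z$;
\item[(iii)] $\Ha$-a.e.\ jump point of $(P,w)$ outside $\partial Z$ belongs to $J_u$. There $|P^+-P^-|=h$, and either $w^+=w^-$, or $w^+=w^-\tau_i$ and $|\nu\times P^-w^-n_i|\le g$ for some $i$.
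\end{itemize}
\end{lemma}

\begin{proof}
{\it Step 1: the set $Z$.}
Consider the dyadic subcubes of $Q_0$ of generations $0,\dots,N$, with $N$ large. For a cube $Q$ of side $\ell$ let $B_Q$ be the concentric ball of radius $3\ell$. Then $3Q\subset B_Q$ and $2B_Q\subset B_{24}$, where dilations are concentric. Call $Q$ \emph{active} if the balls of $Q$ and of all its ancestors are ordered.

By Vitali's lemma, the balls $2B_Q$ with $B_Q$ disordered have a disjoint subfamily whose fivefold dilates cover them all. Since $\sigma$ controls $u$, the squares of the radii of these dilates add up to at most $C\eta$.

Write $J_u$ as a finite union of polygonal faces, on each of which $u^\pm$ are constant. Call a cube $Q$ of generation $N$ \emph{exceptional} unless $u$ is constant in $3Q$, or takes there two values separated by a plane on which $g\le\kappa$. If $Q$ is exceptional, then $3Q$ meets the boundary of a face, or two faces, or a face with $g>\kappa$. So there are at most $C(u)2^N+C4^N\G(u,B_{24})/\kappa$ exceptional cubes.

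Let $Z$ be the closed union of the exceptional cubes and of the dilated balls. Then (i) holds for large $N$, and every cube of generation $N$ which meets $Q_0\setminus Z$ is active and not exceptional.

{\it Step 2: labels of the cubes.}
Let $Q$ be active, with side $\ell$, and let $b_Q$ be a twin pair for the ordered ball $B_Q$. The part of $B_Q$ where $d(u,b_Q)>\kappa$ has measure less than $\ell^3/24$. So we can choose $R_Q$ with $[R_Q]\in b_Q$ and $d(u,[R_Q])\le\kappa$ on at least one third of $Q$.

Let $Q'$ be an active cube which is a child of $Q$, or has the same size as $Q$ and touches it. Then $Q'\subset B_Q$ and $|Q'|/3\ge\ell^3/24$. Hence $d([R_{Q'}],b_Q)\le2\kappa$, so that $R_Q$ and $R_{Q'}$ are linked. Put $\gamma_{Q_0}:=I$, and define labels $\gamma_Q\in\Gamma$ of the active cubes, from parent $Q$ to child $Q'$, by
\begin{equation}\label{eq:labels}
\gamma_{Q'}=\gamma_Q\,\gamma(R_Q,R_{Q'}).
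\end{equation}
Then \eqref{eq:labels} also holds for touching active cubes of the same size. This follows by induction on the generation: their parents are active and coincide or touch, and we apply \eqref{eq:cocycle} to the two cubes and their parents.

{\it Step 3: labels of the points.}
Choose one representative for each value of $u$; this gives $R(x)\in u(x)$. Let $x\in Q_0\setminus Z$ lie in the cube $Q$ of generation $N$. Some value of $u$ in $Q$ is within $\kappa$ of $[R_Q]$, and $Q$ is not exceptional. Hence $R_Q$ and $R(x)$ are linked. Define $w(x)\in W$, $o(x)\in\Oc$ and $P(x)$ by
\[
\gamma_x:=\gamma_Q\,\gamma(R_Q,R(x))=w(x)o(x),\qquad P(x):=R(x)\gamma_x^{-1}.
\]
On $Z$ put $P=w=I$. Then (ii) holds.

Let $x,x'\notin Z$ be nearby points on the two sides of a face of $J_u$ or of a dyadic cube. They lie in equal or adjacent cubes $Q,Q'$, and $R(x)$, $R(x')$ are linked. By \eqref{eq:cocycle} and \eqref{eq:labels}, $\gamma_{x'}=\gamma_x\gamma$ with $\gamma:=\gamma(R(x),R(x'))$. If $u(x)=u(x')$, then $\gamma=I$ and $(P,w)$ does not jump. Otherwise $h\le g\le\kappa$, and by uniqueness $\gamma$ realizes the minima defining both $h$ and $g$. Thus
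\[
|P(x')-P(x)|=|R(x')-R(x)\gamma|=h .
\]
If $\gamma\in\Oc$, then $w(x')=w(x)$. If $\gamma\in\tau_j\Oc$, then $|\nu\times R(x)n_j|\le g$. Choosing $i$ with $o(x)n_j=\pm n_i$, we get $w(x')=w(x)\tau_i$ and $R(x)n_j=\pm P(x)w(x)n_i$. This proves (iii).
\end{proof}

\subsection{A conditional estimate}

\begin{proposition}\label{prop:cond}
For every $\delta\in(0,1)$ there are $\eta>0$ and $C_\delta$ such that \eqref{eq:rigid} holds for some twin pair $b$ whenever $\sigma$ controls $u$ in $B_{24}$ and $\sigma(B_{24})+\G(u,B_{24})+\Ha(\Sigma)<\eta$.
\end{proposition}

\begin{proof}
Let $Z,P,w$ be given by Lemma \ref{lem:lift}, and put $H:=\int_{J_u\setminus\Sigma}h\ud\Ha$.

{\it Claim 1: if $\eta$ is small, there is $P_0\in\SO$ with $|P-P_0|\le C_\delta H$ outside a subset of $Q_0$ of measure $\delta/3$.}

For an entry $p$ of $P$ put
\[
t_-:=\inf\{t:|\{p\le t\}|\ge\delta/100\},\qquad t_+:=\sup\{t:|\{p>t\}|\ge\delta/100\}.
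\]
Then $p\in[t_-,t_+]$ outside a set of measure $\delta/50$. For $t_-<t<t_+$ the set $\{p>t\}$ has perimeter at least $c\delta^{2/3}$ in $Q_0$. If $\eta$ is small, at least half of this perimeter lies outside $\partial Z\cup\Sigma$. The coarea formula and Lemma \ref{lem:lift}(iii) give $t_+-t_-\le C\delta^{-2/3}H$. Take for $P_0$ a value of $P$ whose nine entries lie in the corresponding intervals.

{\it Claim 2: if $\eta$ is small, there is an edge of $W$ which contains $w(x)$ for all $x\in B_1$ outside a set of measure $\delta/3$.}

Suppose that this fails for triples $(Z_k,P_k,w_k)$ with $\eta_k\to0$. We use only properties (i) and (iii), which are preserved when $(P_k,w_k)$ is replaced by $(P_kv,v^{-1}w_k)$ with $v\in W$. So we may assume that $I$ is a median of the distribution of $w_k$ on $B_1$. Since $|DP_k|(Q_0)\le C\eta_k$, a subsequence of $P_k$ converges in $L^1$ to a constant rotation $R$. We may also assume that $\chi_S(w_k)\rightharpoonup f_S$ weakly$^*$ for every branch $S$.

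Let $\zeta$ be a unit vector orthogonal to $n_S$. Outside $\partial Z_k$, the function $\chi_S(w_k)$ jumps only where $w_k$ crosses the edge which bounds $S$. At such points $|\nu\times P_k^-n_S|\le g$, and therefore $|\nu\cdot P_k^-\zeta|\le g$. Since the jumps of $P_k$ outside $\partial Z_k$ are at most $g$, the measures
\[
\curl\big(\chi_S(w_k)P_kn_S\big)\qquad\text{and}\qquad\dive\big(\chi_S(w_k)P_k\zeta\big)
\]
have mass at most $C\eta_k$ in $Q_0$. In the limit $R\zeta\cdot\nabla f_S=0$ for all such $\zeta$, so $f_S$ is a function of $x\cdot Rn_S$.

Let $S\ne S'$ be branches at one vertex, and choose $\zeta\perp n_{S'}$ with $\zeta\cdot n_S\ne0$. As $S\cap S'=\emptyset$, the scalar product of $\chi_S(w_k)P_kn_S$ and $\chi_{S'}(w_k)P_k\zeta$ vanishes identically. The div--curl lemma gives $f_Sf_{S'}=0$. By Lemma \ref{lem:cross}, for some $i$ the set $\{x\in B_1:w_k(x)\notin\{I,\tau_i\}\}$ has measure tending to zero. This is a contradiction.

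{\it Conclusion.} Take $\eta$ so small that also $|Z|\le\delta/3$. If $\{v,v\tau_i\}$ is the edge of Claim 2, then $b:=\{[P_0v],[P_0v\tau_i]\}$ satisfies \eqref{eq:rigid}.
\end{proof}

\subsection{The cost of disorder}
We call a smooth map $\Phi:\SO\to\R^3$ a \emph{twin flux} if
\begin{equation}\label{eq:flux}
\big(\Phi(R\tau_i)-\Phi(R)\big)\cdot Rn_i=0\qquad\text{for all $R$ and }i .
\end{equation}
For any map $\Phi$ on $\SO$ we put $\overline\Phi([R]):=\sum_{o\in\Oc}\Phi(Ro)$. If $\tau_io=o\tau_j$, then $Rn_i=\pm Ron_j$. Summing \eqref{eq:flux} at the points $Ro$, we see that a twin flux satisfies $(\overline\Phi([R\tau_i])-\overline\Phi([R]))\cdot Rn_i=0$. As $\overline\Phi$ is Lipschitz, it follows that $|(\overline\Phi(u^+)-\overline\Phi(u^-))\cdot\nu|\le C_\Phi\, g$ on $J_u$. That is,
\begin{equation}\label{eq:div}
|\dive\overline\Phi(u)|(U)\le C_\Phi\,\G(u,U)
\end{equation}
for every orientation field $u$ on $U$.

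\begin{proposition}\label{prop:gap}
There is $\theta>0$ such that $\G(u,B_{2r}(x))\ge\theta r^2$ for every orientation field $u$ on $B_{2r}(x)$ for which $B_r(x)$ is disordered.
\end{proposition}

\begin{proof}
Assume the contrary. By scaling, for each $k$ there is a field $u$ on $B_2$ for which $B_1$ is disordered and $\G(u,B_2)<1/k$.

{\it Step 1: almost minimal counterexamples.}
Choose $s>0$ so small that $\mu:=(g+s)\Ha|_{J_u}$ has mass less than $1/k$. In a disordered ball $B_r(x)$ no value of $u$ occupies more than a fraction $1-\kappa$ of the volume. The relative isoperimetric inequality gives $\Ha(J_u\cap B_r(x))\ge cr^2$. Hence the infimum of $r^{-2}\mu(B_{2r}(x))$, over disordered balls with $B_{2r}(x)\subset B_2$, is positive. Take a ball which attains it within a factor $2$, and rescale this ball to $B_1$.

We obtain fields $u_k$ on $B_2$ and measures $\mu_k$ such that $B_1$ is disordered for $u_k$, $\G(u_k,B_2)\le\mu_k(B_2)\to0$, and
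\[
\sigma_k:=2\mu_k/\mu_k(B_2)\quad\text{controls $u_k$ in }B_2 .
\]
Along a subsequence, $\sigma_k$ converges weakly$^*$ to a finite measure $\sigma$, and $u_k$ generates a Young measure $(m_x)_{x\in B_2}$ on $\M$.

{\it Step 2: for a.e.\ $x\in B_2$,}
\begin{equation}\label{eq:atoms}
\lim_{r\to0}\ \sup_{b}\ \frac1{|B_r|}\int_{B_r(x)}m_y(b)\ud y=1,
\end{equation}
{\it where $b$ runs over the twin pairs.}

For a.e.\ $x$ we have $\sigma(\overline{B_{24r}(x)})=O(r^3)=o(r^2)$. Fix such an $x$ and $\delta>0$. For small $r$, and then large $k$, Proposition \ref{prop:cond} applies to $u_k$ in $B_{24r}(x)$, after rescaling and with $\Sigma=\emptyset$. It gives twin pairs $b_k$ with
\[
d(u_k,b_k)\le C_\delta\,r^{-2}\G(u_k,B_2)
\]
in $B_r(x)$ outside a set of measure $\delta r^3$. The right-hand side tends to zero as $k\to\infty$. So a limit point $b$ of $(b_k)$ satisfies $\int_{B_r(x)}m_y(b)\ud y\ge|B_r|-\delta r^3$.

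{\it Step 3: only one family occurs.}
By \eqref{eq:div}, $\dive\int\overline\Phi\ud m_x=0$ in $B_2$ for every twin flux $\Phi$. Theorem \ref{thm:laws} in the Appendix then gives, for every $R\in\SO$:
\begin{itemize}
\item[(a)] the mass $\sum_{w\in W}m_x(\{[Rw]\})$ of the family of $[R]$ is constant in $B_2$;
\item[(b)] for each branch $S$, the function $f_S(x):=\sum_{w\in S}m_x(\{[Rw]\})$ depends only on $x\cdot Rn_S$.
\end{itemize}
Indeed, for (a) we apply that theorem to constant maps $\Psi$, and for (b) to $\Psi=\chi_S\,\zeta$ with $\zeta\perp Rn_S$.

Each twin pair lies in one family. By \eqref{eq:atoms} and (a), there are families of mass arbitrarily near $1$. At most one family has mass larger than $\frac12$, so that family has mass $1$. Let $[R]$ belong to it. Replacing $R$ by $Rv$, we may assume that $I$ is a median of the probability measure $w\mapsto|B_1|^{-1}\int_{B_1}m_x(\{[Rw]\})\ud x$.

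{\it Step 4: conclusion.}
Let $S\neq S'$ be branches at one vertex. No edge of $W$ meets both, so no twin pair meets both $\{[Rw]:w\in S\}$ and $\{[Rw]:w\in S'\}$. Applying \eqref{eq:atoms} at common Lebesgue points, we get $f_Sf_{S'}=0$ a.e. By Lemma \ref{lem:cross}, there is $i$ such that $m_x$ is carried by $b:=\{[R],[R\tau_i]\}$ for a.e.\ $x\in B_1$. Hence $d(u_k,b)\to0$ in $L^1(B_1)$. So $B_1$ is ordered for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Proposition \ref{prop:gap}, the measure $\theta^{-1}\G(u,\cdot)$ controls $u$ in $B_{24}$. Apply Proposition \ref{prop:cond}.
\end{proof}

\section{Asymptotic behaviour of dense packings}

\subsection{From density to defect energy}

\begin{proposition}\label{prop:energy}
Let $X$ be a packing, let $L\ge1$, and let $U$ be a Borel set of diameter at most $L$. Then $\E_X(U)\le CD$, where
\[
D:=\big(\sqrt2\,|U|-\sharp(X\cap U)\big)^++L^2+|\partial U+B_1| .
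\]
\end{proposition}

\begin{proof}
By a covering argument, a neighbourhood of $\partial U$ of any fixed width has volume at most $CD$.

{\it Step 1: singular cubes.}
Take $X\cap U$ together with the points of $\Lambda$ at distance at least $1$ from $U$, and add points until the packing is saturated. Call the result $X'$, and let $k$ be the number of added points. Since $\Lambda$ has covering radius $2^{-1/2}$, these lie in $U+B_2$. Let $B$ be a ball of radius $L+3$ containing $U+B_2$. Then
\[
\sharp(X'\cap B)\ge\sharp(X\cap U)+k+\sqrt2\,(|B|-|U|)-CD\ge\sqrt2\,|B|+k-CD .
\]
The Voronoi cells of $X'\cap B$ lie within distance $1$ of $B$. Theorem \ref{thm:hales}(a), applied to $X'$, gives
\[
\sum_{x\in X'\cap B}\xi(x)\le|B|+CL^2-2^{-1/2}\,\sharp(X'\cap B)\le CD-2^{-1/2}k .
\]
By Theorem \ref{thm:hales}(b) and (c), we have $k\le CD$, and at most $CD$ points of $X'\cap B$ have fewer than twelve neighbours within distance $1+\alpha_0$. If $B_{\rho+2}(z)$ lies in $U$ and contains no point of these two kinds, then $z$ is regular for $X$, by saturation and Corollary \ref{cor:local}. So at most $CD$ singular cubes meet $U+B_{20}$.

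{\it Step 2: elongations.}
Near a regular tetrahedron or octahedron, the volume is a smooth function of the edge lengths. At the regular cell its partial derivatives are equal, by symmetry, and positive, by scaling. The elongations of the edges of a cell lie in $[0,2\delta_0]$. Hence the volume of a cell exceeds the regular volume, $\sqrt2/12$ or $\sqrt2/3$, by at least $c$ times the total elongation of its edges.

Let $X_0$ be the set of points of $X\cap U$ in regular cubes. Then $\sharp X_0\ge\sqrt2|U|-CD$. The cells with a vertex in $X_0$ have disjoint interiors and lie in $U+B_2$. Their regular volumes add up to at least
\[
\Big(\frac84\cdot\frac{\sqrt2}{12}+\frac66\cdot\frac{\sqrt2}3\Big)\sharp X_0=2^{-1/2}\,\sharp X_0 .
\]
So the bonds with an endpoint in $X_0$ have total elongation at most $C(|U+B_2|-2^{-1/2}\sharp X_0)\le CD$. There are at most $CD$ other bonds in $U+B_{20}$. Together with Step 1, this proves the proposition.
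\end{proof}

\subsection{Long-range order}
We say that a ball $B_L(x)$ is \emph{$\delta$-crystalline} for $X$ if there is $R\in\SO$ such that all but at most $\delta L^3$ points of $X\cap B_L(x)$ are $(R,\delta)$-aligned.

\begin{proposition}\label{prop:ball}
For every $\delta\in(0,1)$ there is $\eta>0$ such that, for every packing $X$ and every $L\ge1$, the bound $\E_X(B_{150L}(x))\le\eta L^2$ implies that $B_L(x)$ is $\delta$-crystalline.
\end{proposition}

\begin{proof}
Let $\delta'$ be a small multiple of $\delta$. If $\eta$ is small, then \eqref{eq:GE} and Theorem \ref{thm:rigid}, rescaled by $5L$, give a twin pair $b=\{[R],[R\tau_1]\}$ with $d(u_X,b)\le\delta'$ in $B_{5L}(x)$ outside a set $F$ of measure $\delta'L^3$.

Let $y\in X\cap B_L(x)$. Suppose that $e\le\delta'$ on all unit cubes meeting $B_2(y)$, and that no cell at $y$ is contained in $F$ up to a null set. Then the cells at $y$ are within $C\delta'$ of regular cells with orientation in $b$. The twelve bonds at $y$ are edges of these cells, so $y$ is $(R,C\delta')$-aligned. The number of remaining points is at most $C\eta L^2/\delta'+C\delta'L^3$. This is at most $\delta L^3$ for suitable $\delta'$ and $\eta$.
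\end{proof}

\begin{theorem}\label{thm:container}
Let $K\subset\R^3$ be a bounded open set with Lipschitz boundary, let $M\ge0$ and $\delta\in(0,1)$. There are $s>0$ and $\lambda_0$ with the following property. Let $\lambda\ge\lambda_0$, and let $X\subset\lambda\overline K$ be a packing with
\begin{equation}\label{eq:dense}
\sharp X\ge\sqrt2\,|K|\lambda^3-M\lambda^2 .
\end{equation}
Partition $\R^3$ by a grid of cubes of side $s\lambda$. Then one can assign a rotation $R_Q$ to each cube $Q$ so that at least $(1-\delta)\sharp X$ points of $X$ are $(R_Q,\delta)$-aligned for the cube $Q$ containing them.

In particular, this holds for all packings of maximal cardinality in $\lambda\overline K$.
\end{theorem}

\begin{proof}
Let $C'$ denote constants depending on $K$ and $M$. By Proposition \ref{prop:energy}, $\E_X(\lambda\overline K)\le C'\lambda^2$. Fix $\delta'\le\delta$, let $\eta$ correspond to $\delta'$ in Proposition \ref{prop:ball}, and put $L:=s\lambda$, with $s<1$ and $\lambda_0\ge1/s$. Denote by $x_Q$ the centre of $Q$.

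The cubes for which $B_{150L}(x_Q)\not\subset\lambda K$ contain at most $C's\lambda^3$ points of $X$. Since the balls $B_{150L}(x_Q)$ have bounded overlap, at most $C'\lambda^2/(\eta L^2)$ other cubes satisfy $\E_X(B_{150L}(x_Q))>\eta L^2$. These contain at most $C's\lambda^3/\eta$ points. Each remaining cube lies in a $\delta'$-crystalline ball $B_L(x_Q)$, which provides $R_Q$. So the total number of points which are not aligned is at most $C'(s+s/\eta+\delta')\lambda^3$. Choose first $\delta'$ and then $s$ small, and $\lambda_0$ large.

Finally, averaging over the translates of $\Lambda$ shows that a packing of maximal cardinality satisfies \eqref{eq:dense} with $M=0$.
\end{proof}

\begin{theorem}\label{thm:infinite}
For every $\delta\in(0,1)$ there is $c_\delta>0$ with the following property. Let $\ep>0$, and let $X$ be a packing with $\sharp(X\cap B_{r_k})\ge(1-\ep)\sqrt2\,|B_{r_k}|$ for some radii $r_k\to\infty$. If $1\le L\le c_\delta/\ep$, then
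\[
\liminf_{k\to\infty}\frac{|\{x\in B_{r_k}:\ B_L(x)\text{ is $\delta$-crystalline}\}|}{|B_{r_k}|}\ge1-\delta .
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:energy} and Fubini's theorem, the mean of $\E_X(B_{150L}(x))$ over $x\in B_{r_k}$ is at most $C\ep L^3+o(1)$. So the hypothesis of Proposition \ref{prop:ball} fails on a fraction at most $C\ep L/\eta+o(1)$ of $B_{r_k}$.
\end{proof}

\begin{remark}
The scales in both theorems are optimal. Choose $R$ so that $[R]$ is neither $[I]$ nor one of its twins. Fill the cubes of a checkerboard of side $\ell$ alternately with $\Lambda$ and $R\Lambda$, and delete the points within distance $\frac12$ of the walls. The density deficit is $O(1/\ell)$, and for small $\delta$ no ball of radius much larger than $\ell$ is $\delta$-crystalline. Thus the order $1/\ep$ cannot be improved. Taking $\ell=\lambda/M$, with $M\to\infty$ arbitrarily slowly, shows that $M$ must stay bounded in \eqref{eq:dense}.
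\end{remark}

\subsection{Compactness}
We first show that, at the price of additional jumps, the elastic part of the misorientation can be made small.

\begin{lemma}\label{lem:straight}
For every packing $X$ and integer $t\ge10$ there are an orientation field $u^t$ and a Borel set $\Sigma^t\subset J_{u^t}$ such that, for every bounded open set $U$ and with $E:=\E_X(U+B_{20t})$,
\begin{gather*}
\G(u^t,U)+\Ha(\Sigma^t\cap U)\le Ct^5E,\qquad\int_Ud(u^t,u_X)\ud x\le Ct^6E,\\
\int_{(J_{u^t}\setminus\Sigma^t)\cap U}h\ud\Ha\le\frac{CE}t .
\end{gather*}
\end{lemma}

\begin{proof}
Consider the cubes $Q$ of the grid $t\Z^3$ and put $s_Q:=\E_X(5Q)$. Call $Q$ \emph{elastic} if $s_Q\le t^{-3}$. On the other cubes put $u^t:=[I]$, and let $\Sigma^t$ be the part of $J_{u^t}$ on their boundaries. Each of these cubes has surface area at most $6t^5s_Q$ and volume at most $t^6s_Q$.

Let $Q$ be elastic. Then all unit cubes in $5Q$ are regular. Cut each octahedral cell into eight tetrahedra from the mean of its vertices, so that every cell has a natural piecewise affine map onto its model. We claim that there is a continuous map $y_Q:3Q\to\R^3$ which on each cell is this map followed by a proper rigid motion. Near any point such a map is provided by the nearby Barlow packing. It is locally unique up to one proper rigid motion, because two proper rigid motions which agree on a piece of a plane are equal. Since $3Q$ is simply connected, the claim follows by continuation.

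We have $\dist(\nabla y_Q,\SO)\le Ce$. The two traces of $\nabla y_Q$ on a face agree on tangent vectors, so its jumps are also at most $Ce$. Hence $\nabla y_Q$ has oscillation at most $Cs_Q$ on $3Q$, and after a rotation $|\nabla y_Q-I|\le Cs_Q$. The symmetric part of $\nabla y_Q-I$ is then bounded by $Ce+Cs_Q^2$. Its integral over $3Q$ is at most $Cs_Q$, because $t^3s_Q\le1$.

By the Korn--Poincar\'e inequality, $y_Q-\mathrm{id}$ is within $Cts_Q$, in $L^1(3Q)$, of an affine map with skew gradient $A$. The bound on $\nabla y_Q-I$ gives $|A|\le Cs_Q$. Compose $y_Q$ with a suitable rigid motion with linear part $\exp(-A)$. The quadratic error has $L^1$ norm at most $Ct^4s_Q^2\le Cts_Q$, and we obtain
\begin{equation}\label{eq:dev}
|\nabla y_Q-I|\le Cs_Q,\qquad\|y_Q-\mathrm{id}\|_{L^1(3Q)}\le Cts_Q .
\end{equation}

For $x\in Q$, let $u^t(x)$ be the orientation of the regular cell which is the image under $y_Q$ of the cell containing $x$. Inside $Q$ we have $h=0$, $g\le Cs_Q$ and $d(u^t,u_X)\le Cs_Q$, and the jump set has area at most $Ct^3$.

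Finally, let $Q,Q'$ be adjacent elastic cubes and put $s:=s_Q+s_{Q'}$. On $3Q\cap3Q'$ we have $y_Q=F\circ y_{Q'}$ for a proper rigid motion $F$. By \eqref{eq:dev}, $\|F-\mathrm{id}\|_{L^1(Q)}\le Cts$, so that $|\nabla F-I|\le Ct^{-3}s$. On the common face, which has area $t^2$, we therefore have $h\le Ct^{-3}s$ and $g\le Cs$. Summing over the cubes proves the three estimates.
\end{proof}

\begin{theorem}\label{thm:compact}
Let $\Omega\subset\R^3$ be open, let $\lambda_k\to\infty$, and let $X_k$ be packings with $\sup_k\lambda_k^{-2}\E_{X_k}(\lambda_k\Omega)<\infty$. Put $u_k(x):=u_{X_k}(\lambda_kx)$. Then there are a subsequence and a measurable map $R:\Omega\to\SO$ such that:
\begin{itemize}
\item[(i)] $d\big(u_k,\{[R],[R\tau_1]\}\big)\to0$ in $L^1_{\mathrm{loc}}(\Omega)$;
\item[(ii)] $R$ is approximately differentiable a.e.\ in $\Omega$, and its approximate gradient is zero.
\end{itemize}
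The hypothesis holds, with $\Omega=K$, for packings as in Theorem \ref{thm:container}.
\end{theorem}

\begin{proof}
The last statement follows from Proposition \ref{prop:energy}. Along a subsequence, $u_k$ generates a Young measure $(m_x)$, and the measures $A\mapsto\lambda_k^{-2}\E_{X_k}(\lambda_kA)$ converge weakly$^*$ in $\Omega$ to a finite measure $\mu$.

{\it Claim: for a.e.\ $x_0\in\Omega$ there are twin pairs $b_r$ with}
\begin{equation}\label{eq:flat}
\lim_{r\to0}\frac1{r^3}\int_{B_r(x_0)}m_x\big(\{a\in\M:\ d(a,b_r)>r^{8/7}\}\big)\ud x=0 .
\end{equation}
For a.e.\ $x_0$ we have $\mu(\overline{B_{25r}(x_0)})=O(r^3)$. Put $t:=\lceil r^{-1/6}\rceil$, apply Lemma \ref{lem:straight} to $X_k$, and rescale the ball $\lambda_kB_{24r}(x_0)$ to $B_{24}$. For large $k$ the rescaled field and set satisfy
\[
\G(u^t,B_{24})+\Ha(\Sigma^t)=O(t^5r)=O(r^{1/6}),\qquad\int_{J_{u^t}\setminus\Sigma^t}h\ud\Ha=O(r/t)=O(r^{7/6}).
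\]
Fix $\delta>0$. If $r$ is small, Theorem \ref{thm:rigid} shows that this field is within $\frac12r^{8/7}$ of a twin pair in $B_1$, outside a set of measure $\delta$. Its $L^1$ distance from the rescaled field $u_{X_k}$ is $O(t^6/\lambda_k)$, which tends to zero as $k\to\infty$. Passing to a limit point of the twin pairs, we find that the normalized integral in \eqref{eq:flat} is at most $\delta$ for some $b_r$. As $\delta$ is arbitrary, the claim follows.

{\it Proof of (i).} If $x_0$ is also a Lebesgue point of $x\mapsto m_x$, then by \eqref{eq:flat} any limit point of $b_r$ carries $m_{x_0}$. So we can choose $R(x)$ measurably in such a way that $m_x$ is carried by $\{[R(x)],[R(x)\tau_1]\}$ and $m_x(\{[R(x)]\})\ge\frac12$ for a.e.\ $x$. This gives (i).

{\it Proof of (ii).} Let $x_0$ satisfy \eqref{eq:flat} and be a point of approximate continuity of $R$. The two cosets in $b_r$ consist of $48$ rotations with mutual distances at least $\frac13$, since the elements of $\Gamma_1$ have entries in $\frac13\Z$. For $x\in B_r(x_0)$ outside a set of measure $o(r^3)$, the rotation $R(x)$ is within $r^{8/7}$ of one of these, and within $\frac1{10}$ of $R(x_0)$. For small $r$ it is therefore always the same one, say $R_r$. Comparing the radii $r$ and $r/2$ gives $|R_r-R_{r/2}|\le2r^{8/7}$, and $R_r\to R(x_0)$ by approximate continuity. Thus $|R(x)-R(x_0)|\le Cr^{8/7}$ in $B_r(x_0)$ outside a set of measure $o(r^3)$, which proves (ii).
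\end{proof}

\subsection{Elastic pair potentials}
Let $0<\alpha\le\alpha_0$, with $\alpha_0$ as in Corollary \ref{cor:local}, and let $\beta>0$. Consider a potential $V$ with
\[
V(r)=+\infty\ \text{ if }r<1,\qquad V(r)\ge-1+\beta(r-1)\ \text{ if }1\le r\le1+\alpha,\qquad V(r)\ge0\ \text{ if }r>1+\alpha,
\]
and put $E_V(X):=\frac12\sum_{x\ne y}V(|x-y|)$. This class contains the Heitmann--Radin potential, as well as narrow affine wells, in which bonds can stretch. If $V(1)=-1$ and $V=0$ on $(1+\alpha,\infty)$, then all Barlow packings have the same energy per particle. In that case minimizers satisfy the bound in the next statement, as one sees by comparison with a ball in $\Lambda$.

\begin{corollary}\label{cor:soft}
Let $\sharp X_N=N$ and $E_V(X_N)\le-6N+MN^{2/3}$, and put $\lambda_N:=N^{1/3}$. Then, along a subsequence,
\[
\frac1N\sum_{x\in X_N}\delta_{x/\lambda_N}\overset*\rightharpoonup\sqrt2\,\chi_G\ud x
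\]
for a set $G$ of finite perimeter. Moreover, the conclusions of Theorem \ref{thm:compact} hold, with $\Omega=\R^3$, for the packings $X_N':=X_N\cup\{y\in\Lambda:\dist(y,X_N)\ge1\}$ obtained by filling the empty space.
\end{corollary}

\begin{proof}
Call a point of $X_N$ deficient if it has fewer than twelve neighbours within distance $1+\alpha$, and let $k_N$ be the number of such points. Let $S_N$ be the total elongation of the bonds of length at most $1+\alpha$. No point has thirteen such bonds, so
\[
\tfrac12k_N+\beta S_N\le E_V(X_N)+6N\le M\lambda_N^2 .
\]

If $\dist(z,X_N)>22$, then $X_N'=\Lambda$ in $B_{21}(z)$, and $e=0$ on $q_z$. Otherwise take $x\in X_N$ within distance $22$ of $z$. Unless $B_\rho(x)$ contains a deficient point, $X_N$ is close to a Barlow packing in $B_{50}(x)$. In that case no point is added in $B_{48}(x)$, the cube $q_z$ is regular, and all bonds in $B_{10}(z)$ are counted in $S_N$. Hence $\E_{X_N'}(\R^3)\le C(k_N+S_N)$, and Theorem \ref{thm:compact} applies.

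Let $G_N$ be the union of the cubes $q_z$ with $\dist(z,X_N)\le2$. By the same argument, $\partial G_N$ lies within bounded distance of the deficient points. So $\lambda_N^{-1}G_N$ has bounded volume and perimeter, and a subsequence converges in $L^1_{\mathrm{loc}}$ to a set $G$ of finite perimeter. Away from the deficient points, $G_N$ is tiled by cells of $X_N$. Share the volume of each cell equally among its vertices. Then each point receives $2^{-1/2}$, up to a total error $C(k_N+S_N)=o(N)$. This proves the convergence of the empirical measures.
\end{proof}

\appendix
\section{Conservation laws on the rotation group}

We show that every bounded solution of \eqref{eq:flux} on a single copy of the tree gives a conservation law, even though the tree is dense in $\SO$. For functions on $\SO$, or on $W$, put
\[
TF(R):=\frac14\sum_{i=1}^4F(R\tau_i).
\]
By Kesten's theorem \cite{Ke}, the norm of $T$ on $\ell^2(W)$ is $\sqrt3/2$. On $\SO$ we use the following result.

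\begin{theorem}[\cite{BG1}, {\cite[Theorem 1]{BG2}}]\label{thm:BG}
Let $g_1,\dots,g_k\in\mathrm{SU}(2)$ have algebraic entries and generate a dense subgroup. Then, on the functions of mean zero in $L^2(\mathrm{SU}(2))$, the spectrum of the average of the translations by $g_1^{\pm1},\dots,g_k^{\pm1}$ is bounded above by a constant smaller than $1$.
\end{theorem}

It follows that $T$ has norm $\varrho<1$ on the functions of mean zero in $L^2(\SO)$. Indeed, otherwise there are such functions $F_j$ of norm one with $\|TF_j\|_{L^2}\to1$, and they are asymptotically invariant under right translation by the products $\tau_1\tau_i$. By Lemma \ref{lem:free} these products generate a nonabelian free group. It is dense, because proper closed subgroups of $\SO$ are virtually abelian. Their lifts to $\mathrm{SU}(2)$ have algebraic entries and generate a dense subgroup, so we contradict Theorem \ref{thm:BG}.

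The operator $T$ commutes with the Laplacian $\Delta$ of $\SO$, and $H^2\subset L^\infty$ in dimension three. So, if $F$ is smooth with mean $\langle F\rangle$, then $T^jF-\langle F\rangle$ decays like $\varrho^j$ in every Sobolev space, and
\begin{equation}\label{eq:mix}
\|T^jF-\langle F\rangle\|_\infty\le C\varrho^j\,\|(1-\Delta)F\|_{L^2}.
\end{equation}

\begin{theorem}\label{thm:laws}
Let $U\subset\R^3$ be open, and let $(m_x)_{x\in U}$ be a measurable family of probability measures on $\M$ such that $\dive\int\overline\Phi\ud m_x=0$ for every twin flux $\Phi$. Let $R_0\in\SO$, and let $\Psi:W\to\R^3$ be bounded and satisfy
\[
\big(\Psi(w\tau_i)-\Psi(w)\big)\cdot R_0wn_i=0\qquad\text{for all $w$ and }i .
\]
Then $\dive\sum_{w\in W}\Psi(w)\,m_x(\{[R_0w]\})=0$ in the sense of distributions in $U$.
\end{theorem}

\begin{proof}
{\it Notation.} Fix $\phi\in C_c^\infty(U)$. For a bounded Borel map $\Phi:\SO\to\R^3$ put
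\[
\mathcal L(\Phi):=\int_U\nabla\phi(x)\cdot\int_\M\overline\Phi\ud m_x\ud x .
\]
The functional $\mathcal L$ vanishes on twin fluxes, is continuous under bounded pointwise convergence, and satisfies $|\mathcal L(\Phi)|\le C_\phi\sup|\Phi|$. For four functions $\varphi=(\varphi_1,\dots,\varphi_4)$ on $\SO$ set
\[
\Phi[\varphi](R):=\frac34\sum_i\varphi_i(R)\,Rn_i .
\]
If $\sum_i\varphi_i=0$, then $\Phi[\varphi](R)\cdot Rn_i=\varphi_i(R)$ by \eqref{eq:normals}. If moreover the $\varphi_i$ are smooth and $\varphi_i(R\tau_i)=\varphi_i(R)$, then $\Phi[\varphi]$ is a twin flux, because $\tau_in_i=n_i$.

For a function $\psi$ on the edges of $W$ write $\psi_i(w):=\psi(\{w,w\tau_i\})$. We regard $\psi_i$ as a function on $\SO$, with value $\psi_i(w)$ at $R_0w$ and value zero outside $R_0W$. By hypothesis,
\[
\psi(\{w,w\tau_i\}):=\Psi(w)\cdot R_0wn_i
\]
is a well-defined bounded function on the edges. By \eqref{eq:normals}, $\sum_i\psi_i=0$ and $\Phi[\psi](R_0w)=\Psi(w)$. Since $W\cap\Oc=\{I\}$, it remains to prove that $\mathcal L(\Phi[\psi])=0$. We may assume $|\psi|\le1$.

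{\it Step 1: truncation.}
The depth of an edge is the distance from $I$ of its farther endpoint. For $p,q\ge1$ define $\psi^{p,q}$ as follows. It equals $\psi$ on edges of depth at most $p$. On an edge of depth in $(p,p+q]$ it equals $-\frac13$ times its value on the preceding edge. On deeper edges it vanishes.

Then $|\psi^{p,q}|\le1$. The function $a:=\sum_i\psi_i^{p,q}$ is supported on the $4\cdot3^{p+q-1}$ vertices at distance $p+q$ from $I$, and $|a|\le3^{-q}$. Hence
\begin{equation}\label{eq:a}
\|a\|_{\ell^2(W)}\le C\,3^{(p-q)/2}.
\end{equation}

{\it Step 2: smoothing.}
Fix $p,q$, let $N$ be large, and put $r:=\frac12\,3^{-(p+q+N)}$. Let $\omega:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and supported in $[0,1)$. For a finitely supported $f:W\to\R$ put
\[
Ef(R):=\sum_{w\in W}f(w)\,\omega\big(|R-R_0w|/r\big).
\]
The operator $E$ commutes with right translation by each $\tau_i$, and hence with $T$. Words of length at most $p+q+N$ have entries in $3^{-(p+q+N)}\Z$, so distinct ones are at distance at least $2r$. If $f$ is supported on such words, then $\|Ef\|_\infty=\|f\|_\infty$.

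Put $F:=Ea$. For $j\le N$ the function $T^ja$ is supported on such words, and $T^jF=ET^ja$. Using Kesten's theorem for $j\le N$, and the fact that $T$ does not increase the supremum norm for $j>N$, we get
\begin{equation}\label{eq:early}
\|T^jF\|_\infty\le\Big(\frac{\sqrt3}2\Big)^{\min\{j,N\}}\|a\|_{\ell^2},\qquad|\langle F\rangle|=|\langle T^NF\rangle|\le\Big(\frac{\sqrt3}2\Big)^N\|a\|_{\ell^2}.
\end{equation}

{\it Step 3: correction.}
The function
\[
H:=\frac18\langle F\rangle+\frac14\sum_{j\ge0}(-1)^j\big(T^jF-\langle F\rangle\big)
\]
is smooth and solves $4(H+TH)=F$. Choose an integer $k$ with $9\varrho^k\le\frac12$. We estimate the terms with $j<kN$ by \eqref{eq:early}. For the others we use \eqref{eq:mix} and the bound $\|(1-\Delta)F\|_{L^2}\le C_{p,q}\,9^N$. This gives
\[
\|H\|_\infty\le C\Big(1+kN\Big(\frac{\sqrt3}2\Big)^N\Big)\|a\|_{\ell^2}+C_{p,q}\,2^{-N},
\]
so that $\limsup_{N\to\infty}\|H\|_\infty\le C\|a\|_{\ell^2}$. The smooth functions
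\[
\varphi_i(R):=E\psi^{p,q}_i(R)-H(R)-H(R\tau_i)
\]
satisfy $\varphi_i(R\tau_i)=\varphi_i(R)$ and $\sum_i\varphi_i=F-4H-4TH=0$. Therefore $\Phi[\varphi]$ is a twin flux, and $\mathcal L(\Phi[\varphi])=0$.

{\it Conclusion.} As $N\to\infty$, the functions $E\psi_i^{p,q}$ converge to $\psi_i^{p,q}$ boundedly and pointwise on $\SO$. By Step 3 and \eqref{eq:a},
\[
|\mathcal L(\Phi[\psi^{p,q}])|\le C_\phi\,3^{(p-q)/2}.
\]
Take $q=2p$ and let $p\to\infty$. Then $\psi^{p,2p}\to\psi$ boundedly and pointwise, and $\mathcal L(\Phi[\psi])=0$ follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{AFS} Y. Au Yeung, G. Friesecke, B. Schmidt, Minimizing atomic configurations of short range pair potentials in two dimensions: crystallization in the Wulff shape, \emph{Calc. Var. Partial Differential Equations} 44 (2012), 81--100.

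\bibitem{BL} X. Blanc, M. Lewin, The crystallization conjecture: a review, \emph{EMS Surv. Math. Sci.} 2 (2015), 255--306.

\bibitem{BRR} K. J. B\"or\"oczky, D. Radchenko, J. P. G. Ramos, A quantitative stability result for the sphere packing problem in dimensions 8 and 24, arXiv:2303.07908.

\bibitem{BG1} J. Bourgain, A. Gamburd, On the spectral gap for finitely-generated subgroups of SU(2), \emph{Invent. Math.} 171 (2008), 83--121.

\bibitem{BG2} J. Bourgain, A. Gamburd, A spectral gap theorem in $SU(d)$, \emph{J. Eur. Math. Soc.} 14 (2012), 1455--1511.

\bibitem{CO} A. Capella, F. Otto, A rigidity result for a perturbation of the geometrically linear three-well problem, \emph{Comm. Pure Appl. Math.} 62 (2009), 1632--1669.

\bibitem{CKL} M. Cicalese, L. Kreutz, G. P. Leonardi, Emergence of Wulff-crystals from atomistic systems on the FCC and HCP lattices, arXiv:2204.12892.

\bibitem{DNP} L. De Luca, M. Novaga, M. Ponsiglione, $\Gamma$-convergence of the Heitmann--Radin sticky disc energy to the crystalline perimeter, arXiv:1805.08472.

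\bibitem{DKMO} A. DeSimone, R. V. Kohn, S. M\"uller, F. Otto, A compactness result in the gradient theory of phase transitions, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 131 (2001), 833--844.

\bibitem{Ev} L. C. Evans, \emph{Weak Convergence Methods for Nonlinear Partial Differential Equations}, CBMS Regional Conference Series in Mathematics 74, American Mathematical Society, 1990.

\bibitem{FT} G. Fejes T\'oth, A stability criterion to the moment theorem, \emph{Studia Sci. Math. Hungar.} 38 (2001), 209--224.

\bibitem{FH} S. P. Ferguson, T. C. Hales, A formulation of the Kepler conjecture, arXiv:math/9811072.

\bibitem{FlT} L. Flatley, F. Theil, Face-centered cubic crystallization of atomistic configurations, \emph{Arch. Ration. Mech. Anal.} 218 (2015), 363--416.

\bibitem{FGS} M. Fortuna, A. Garroni, E. Spadaro, On the Read--Shockley energy for grain boundaries in poly-crystals, arXiv:2306.07742.

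\bibitem{FKS} M. Friedrich, L. Kreutz, B. Schmidt, Emergence of rigid polycrystals from atomistic systems with Heitmann--Radin sticky disk energy, \emph{Arch. Ration. Mech. Anal.} 240 (2021), 627--698.

\bibitem{H1} T. C. Hales, A proof of the Kepler conjecture, \emph{Ann. of Math.} 162 (2005), 1065--1185.

\bibitem{H2} T. C. Hales, A proof of Fejes T\'oth's conjecture on sphere packings with kissing number twelve, arXiv:1209.6043.

\bibitem{HR} R. C. Heitmann, C. Radin, The ground state for sticky disks, \emph{J. Stat. Phys.} 22 (1980), 281--287.

\bibitem{Ke} H. Kesten, Symmetric random walks on groups, \emph{Trans. Amer. Math. Soc.} 92 (1959), 336--354.

\bibitem{KZ} L. Kreutz, T. Ziereis, Emergence of rigid polycrystals from atomistic systems with general interactions, arXiv:2604.19239.

\bibitem{LL} G. Lauteri, S. Luckhaus, An energy estimate for dislocation configurations and the emergence of Cosserat-type structures in metal plasticity, arXiv:1608.06155.

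\bibitem{Ra} C. Radin, The ground state for soft disks, \emph{J. Stat. Phys.} 26 (1981), 365--373.

\bibitem{RMRK} B. W. Reed, R. W. Minich, R. E. Rudd, M. Kumar, The structure of the cubic coincident site lattice rotation group, \emph{Acta Cryst. A} 60 (2004), 263--277.

\bibitem{Sch} A. Sch\"urmann, On packing spheres into containers, \emph{Doc. Math.} 11 (2006), 393--406.

\bibitem{SvW} K. Sch\"utte, B. L. van der Waerden, Das Problem der dreizehn Kugeln, \emph{Math. Ann.} 125 (1953), 325--334.

\bibitem{Sw} S. \'Swierczkowski, On chains of regular tetrahedra, \emph{Colloq. Math.} 7 (1959), 9--10.

\bibitem{Te} R. Temam, \emph{Mathematical Problems in Plasticity}, Gauthier-Villars, 1985.

\end{thebibliography}

\end{document}
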